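\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}

\title{Absolutely continuous spectrum of the Lloyd model with a power-law hopping at every strength of the disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model $T+\lambda V$ on $\Z^d$, $d\ge1$, with a bounded translation-invariant hopping $T$ and independent Cauchy site energies. The resonance count of Anderson and Levitov predicts that no amount of disorder localizes the particle if the hopping amplitudes oscillate and decay more slowly than $|u|^{-d}$. We prove this in a narrow range of exponents. If the amplitudes are $\pm|u|^{-\alpha}$ with $d/2<\alpha<d/2+10^{-3}$, then for almost every choice of the signs and every $\lambda>0$ the spectrum is almost surely purely absolutely continuous. The same holds for an explicit hopping, a Weierstrass function of the lattice Laplacian, and for the associated random unitary operators. We replace the long hops by absorption, and we control the error in the $\ell^4$ norm by running a hyperbolic Brownian motion at each site.
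\end{abstract}

\section{Introduction}

The Anderson model \cite{And} describes a quantum particle that hops on a lattice with independent random site energies. Its basic question is which hoppings, and which strengths of the disorder, leave the particle localized. In spectral terms, one asks whether the spectrum is pure point or absolutely continuous.

Let $\ep$ be a bounded real function on the torus $\T^d$, the dispersion relation, and let $T$ be the operator on $\ell^2(\Z^d)$ with entries $T_{xy}=\hat\ep(x-y)$. The Hamiltonian is
\begin{equation}\label{H}
H_\lambda=T+\lambda V,\qquad \lambda>0,
\end{equation}
where $V$ is diagonal with independent, identically distributed entries $V_x$. Summable hopping is the best understood case. If $|\hat\ep(u)|\le C|u|^{-\alpha}$ with $\alpha>d$ and the law of $V_x$ is regular, then the spectrum is pure point for large $\lambda$ by the theorem of Aizenman and Molchanov \cite{AM}; see \cite{JS1,JS2} for recent results on power-law hopping. At weak disorder, absolutely continuous spectrum is known on trees \cite{Kle} and, by very recent work, on $\Z^d$ with $d\ge3$ \cite{OAI} and on hyperbolic lattices \cite{BO}. In each of these models, strong disorder restores localization.

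A different picture is predicted for amplitudes of size $|u|^{-\alpha}$ with $\alpha<d$. A site is then in resonance with about $R^{d-\alpha}/\lambda$ sites at distance of order $R$. This number diverges, which led Anderson \cite{And} and Levitov \cite{Lev} to expect transport for every $\lambda$. The count ignores interference, and it is believed to fail for amplitudes of constant sign \cite{BM,DKSS}. It is expected to hold when they oscillate. One model of oscillation, the power-law random band matrix \cite{MFDQS}, makes all entries of $T$ independent. Lower bounds on its localization length were proved by Fan, Yang and Yin \cite{FYY} for growing bandwidth, and continuous spectrum for a hierarchical version was obtained by von Soosten and Warzel \cite{SW}. A second model, introduced by Nosov, Khaymovich and Kravtsov \cite{NKK}, attaches one random amplitude to each displacement $u$. Their criteria and numerics indicate that extended states survive in it. Only this second model has the form \eqref{H}, and arguments that rely on independent off-diagonal entries do not apply to it. To our knowledge, no operator \eqref{H} was known to have absolutely continuous spectrum at arbitrarily large $\lambda$.

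We prove that such operators exist in every dimension. Throughout, $V_x$ has the standard Cauchy density $\pi^{-1}(1+v^2)^{-1}$, so that \eqref{H} is the model of Lloyd \cite{Llo}. As in the work of Fishman, Grempel and Prange \cite{FGP}, a Cayley transform turns $V$ into uniform random phases and, at real energies, turns $T$ into a unitary operator $S$. Damping the entries of $S$ beyond distance $R$ leaves a strict contraction, and the lost norm acts like an imaginary part of the energy. In operator norm, the discarded entries are too large to be treated as a perturbation. They are, however, spread over many sites, so their $\ell^4$ norm is very small. Our main estimate, Proposition~\ref{prop:finite}, shows that this is enough.

To prove that estimate, we realize each phase as the endpoint of a Brownian motion in the unit disc. This refines Lloyd's observation that Cauchy averaging is the mean value property. Following a resolvent along a diffusion is a familiar method in random matrix theory; see, for example, \cite{SW2}. Cauchy averaging is also used in \cite{BO}, and martingales attached to the Cauchy potential are studied by Sabot \cite{Sab}.

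Section~\ref{sec:results} contains the statements. In Section~\ref{sec:model} we reduce the Green function to a model problem for contractions, which we analyze in Section~\ref{sec:analysis}. The theorems are proved in Section~\ref{sec:proof}. Two standard concentration inequalities are recalled in the appendix.

\paragraph{Notations}
\begin{itemize}
\item $\T^d=(\R/2\pi\Z)^d$ carries the normalized measure $dk$, and $\hat f(u)=\int f(k)e^{-iu\cdot k}dk$. The operator with symbol $f$ has entries $\hat f(x-y)$ and norm $\|f\|_\infty$.
\item For a cube or interval $Q$, we write $\avg_Q$ for the mean over $Q$, and
\begin{equation}\label{osc}
\osc_Q(f)^2=\inf_{a\in\mathbb C}\avg_Q|f-a|^2=\tfrac12\avg_{Q\times Q}|f(q)-f(q')|^2 .
\end{equation}
\item $G(z)=(H_\lambda-z)^{-1}$. The positive constants $c,C$ may change from line to line.
\end{itemize}

\section{Statement of results}\label{sec:results}

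We begin with the power-law hopping.

\begin{theorem}\label{thm:signs}
Let $d\ge1$ and $\frac d2<\alpha<\frac d2+\frac1{1000}$. Let $\ep_0$ be a real trigonometric polynomial. Let $\sigma_u=\sigma_{-u}$ be uniform signs, independent for distinct pairs $\pm u$, and put
\begin{equation}\label{signs}
\ep(k)=\ep_0(k)+\sum_{u\ne0}\frac{\sigma_u}{|u|^{\alpha}}\,e^{iu\cdot k}.
\end{equation}
For almost every choice of the signs, $\ep$ is continuous and the following holds for every $\lambda>0$. Almost surely with respect to $V$, the spectrum of $H_\lambda$ equals $\R$ and is purely absolutely continuous.
\end{theorem}

\begin{remark}
One may take for $\ep_0$ a large multiple of $\sum_j\cos k_j$. Hence an arbitrarily weak tail of this kind delocalizes the nearest-neighbour Lloyd model at all energies, even for $d=1$.
\end{remark}

\begin{remark}
The bound $\alpha>d/2$ is needed for $T\delta_0$ to be square summable. The number $1/1000$ comes from the method and has not been optimized. We do not reach the whole predicted range $d/2<\alpha<d$, and the proof uses the Cauchy law in an essential way.
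\end{remark}

Theorem~\ref{thm:signs} follows from a deterministic criterion. Its first condition says that the long hops are spread out. The second says that the dispersion relation is rough at every momentum.

\begin{theorem}\label{thm:crit}
Let $\ep:\T^d\to\R$ be continuous and let $0<84\gamma<\kappa\le1$. Suppose that there are constants $C,c,m,r_0>0$ such that
\begin{itemize}
\item[\rm(A)] $\big|\widehat{e^{i\xi\ep}}(u)\big|\le C(1+|\xi|)^m|u|^{-\kappa}$ for all $\xi\in\R$ and $u\ne0$;
\item[\rm(B)] $\osc_Q(\ep)^2\ge c\,r^{\gamma}$ for every cube $Q$ of side $r\le r_0$.
\end{itemize}
Let $1<p<\frac{\kappa}{42\gamma}-1$. Then, for every $\lambda>0$ and every bounded interval $J$,
\begin{equation}\label{moment}
\sup_{E\in J,\ 0<\nu\le1}\E\,|G_{00}(E+i\nu)|^p<\infty .
\end{equation}
Almost surely, the spectrum of $H_\lambda$ equals $\R$ and is purely absolutely continuous.
\end{theorem}

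The criterion also covers hoppings with no randomness at all.

\begin{corollary}\label{cor:explicit}
Let $d\ge1$ and $0<b<1/1008$. The function
\begin{equation}\label{weier}
\ep(k)=\sum_{j\ge0}2^{-bj}\cos\big(2^j(\cos k_1+\dots+\cos k_d)\big)
\end{equation}
satisfies the hypotheses of Theorem~\ref{thm:crit}. In particular, $H_\lambda$ almost surely has purely absolutely continuous spectrum, for every $\lambda>0$.
\end{corollary}

\subsection*{Application}

Let $\Omega$ be diagonal with independent entries $\omega_x$, uniform on the unit circle, and let $U=\Omega e^{i\tau T}$. This is the Floquet operator of a kicked rotor with random phases and kick potential $\tau\ep$. For unitary operators of this type with a banded kick close to the identity, localization is known \cite{HJS}. A rough kick has the opposite effect, however weak it is.

\begin{corollary}
Let $\ep$ satisfy the hypotheses of Theorem~\ref{thm:crit}. For every real $\tau\ne0$, the spectrum of $U$ is almost surely purely absolutely continuous.
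\end{corollary}

\begin{proof}
For $\frac12\le|w|<1$, put $s=we^{i\tau\ep}$. Since $\ep$ is uniformly continuous, $|s(q)-s(q')|\ge c|\ep(q)-\ep(q')|$ when $q$ and $q'$ are close. By (A), (B) and \eqref{osc}, Proposition~\ref{prop:uniform} below applies to $s$ with a constant independent of $w$. In the notation of Section~\ref{sec:model},
\[
\big((I+wU)(I-wU)^{-1}\big)_{00}=1+2\omega_0X_{00}[s],
\]
so the left side has a bounded $p$-th moment. Its real part is the Poisson integral of the spectral measure of $\delta_0$. By Fatou's lemma, this integral is almost surely bounded in $L^p$ along a sequence of circles tending to the unit circle. The measure therefore has an $L^p$ density. The same holds for every $\delta_x$.
\end{proof}

\section{Model problem}\label{sec:model}

Let $S$ be an operator with $\|S\|\le1-\eta$, where $0<\eta\le1$. Let $\Omega$ be diagonal with entries $|\omega_x|\le1$. The model problem is to estimate the diagonal of
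\begin{equation}\label{X}
X=S(I-\Omega S)^{-1}=S+S\Omega X,\qquad \|X\|\le\eta^{-1}.
\end{equation}
We write $X[s]$ when $S$ has symbol $s$ and the $\omega_x$ are independent and uniform on the unit circle.

Put $\omega_x=(V_x+i)/(V_x-i)$. These variables are independent and uniform, because the $V_x$ are Cauchy. For $\im z>0$, define
\begin{equation}\label{sz}
s_z=\frac{\ep-z+i\lambda}{\ep-z-i\lambda}=1+\frac{2i\lambda}{\ep-z-i\lambda}.
\end{equation}
Then $\|s_z\|_\infty<1$, but $|s_z|\to1$ as $z$ approaches the real axis.

\begin{lemma}\label{lem:cayley}
For $\im z>0$, we have $|G_{00}(z)|\le\lambda^{-1}\big(1+2|X_{00}[s_z]|\big)$.
\end{lemma}

\begin{proof}
Let $a=(T-z)/\lambda$ and $K=(V-i)^{-1}$. Then $S=(a+i)(a-i)^{-1}$ and $\Omega=I+2iK$, so
\[
I-\Omega S=-2i\big(I+K(a+i)\big)(a-i)^{-1}.
\]
Hence $I+K(a+i)$ is invertible, and $(a+i)(I+K(a+i))^{-1}=-2iX$. Therefore
\[
\lambda G(z)=(V+a)^{-1}=\big(I+K(a+i)\big)^{-1}K=K+2iKXK .
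\]
The claim follows because $K$ is diagonal and $\|K\|\le1$.
\end{proof}

We also need the classical fact that M\"obius transformations preserve contractions.

\begin{lemma}\label{lem:mobius}
Suppose that the matrices in \eqref{X} are finite and that $|\omega_x|<1$ for all $x$. Let $h=I-\Omega^*\Omega$. Then
\begin{equation}\label{M}
M=h^{1/2}Xh^{1/2}-\Omega^*
\end{equation}
satisfies $\|M\|\le1$.
\end{lemma}

\begin{proof}
Given a vector $f$, let $g=(I-\Omega S)^{-1}h^{1/2}f$. Then
\[
f=h^{-1/2}(g-\Omega Sg),\qquad Mf=h^{-1/2}(Sg-\Omega^*g).
\]
Apply the scalar identity $|a-\omega a'|^2-|a'-\bar\omega a|^2=(1-|\omega|^2)(|a|^2-|a'|^2)$ in each coordinate. It gives $\|f\|^2-\|Mf\|^2=\|g\|^2-\|Sg\|^2\ge0$.
\end{proof}

\section{Analysis of the model problem}\label{sec:analysis}

The resolvent identity bounds the change of $X$ by the operator norm of the change of $S$. With random phases, the $\ell^4$ norm of the entries can be used instead.

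\begin{proposition}\label{prop:finite}
Let $S,S'$ be $N\times N$ matrices of norm at most $1-\eta$, and put
\[
D=\Big(\frac1N\sum_{x,y}|S'_{xy}-S_{xy}|^4\Big)^{1/4}.
\]
Define $X,X'$ by \eqref{X} with the same independent uniform phases $\omega_1,\dots,\omega_N$. Then
\begin{equation}\label{finite}
\frac1N\sum_x\E|X'_{xx}-X_{xx}|\le5\eta^{-2}D^{1/21}.
\end{equation}
\end{proposition}

The proof occupies the next four subsections.

\subsection{Brownian interpolation}

Let $\beta_1,\dots,\beta_N$ be independent complex Brownian motions with $\E|\beta_x(t)|^2=t$. Define
\begin{equation}\label{sde}
d\omega_x=h_x\,d\beta_x,\qquad h_x=1-|\omega_x|^2,\qquad \omega_x(0)=0,\qquad L_x(t)=\int_0^t\bar\omega_x\,d\beta_x .
\end{equation}
As long as $h_x>0$, It\^o's formula gives $dh_x=-2h_x\re dL_x-h_x^2\,dt$ and $d\langle\re L_x\rangle=\frac12|\omega_x|^2dt$. Hence
\begin{equation}\label{h}
h_x(t)=e^{-2\re L_x(t)-t}.
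\end{equation}
Since $\langle\re L_x\rangle_t\le t/2$, the process stays in the open disc for all times. Moreover, $\E h_x(t)^a\le e^{(a^2-a)t}$ for real $a$. The choices $a=\pm\frac12$ yield
\begin{equation}\label{hmom}
\E\,h_x(t)^{1/2}\le e^{-t/4},\qquad \PP\big(h_x(t)<e^{-2t}\big)\le e^{-t}\,\E\,h_x(t)^{-1/2}\le e^{-t/4}.
\end{equation}

The bounded martingale $\omega_x(t)$ converges, and by \eqref{hmom} its limit lies on the unit circle. The limit is uniform by rotation invariance. We may therefore take $\omega_x(\infty)$ as the phases in Proposition~\ref{prop:finite}. Given the past up to time $t$, the conditional mean of $|\omega_x(\infty)-\omega_x(t)|^2$ is $h_x(t)$. By Jensen's inequality and \eqref{hmom},
\begin{equation}\label{tail}
\E|\omega_x(\infty)-\omega_x(t)|\le e^{-t/4}.
\end{equation}

\subsection{Normalization}

Let $X(t),X'(t)$ be given by \eqref{X} with the entries $\omega_x(t)$. Let $M(t),M'(t)$ be the corresponding contractions \eqref{M}, and put $Y=X'-X$. The differentials in \eqref{sde} contain no $d\bar\beta$, and $d\beta_x\,d\beta_y=0$ for all $x,y$. Holomorphic functions of the $\omega_x$ and $L_x$ thus obey the ordinary chain rule. In particular $dX=X\,d\Omega\,X$, and
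\begin{equation}\label{dY}
dY=X'\,d\Omega\,Y+Y\,d\Omega\,X .
\end{equation}
We introduce
\begin{equation}\label{Z}
Z_{xy}=e^{-L_x-L_y}\,Y_{xy},\qquad\text{so that}\qquad |Z_{xy}|=e^{t}\sqrt{h_xh_y}\,|Y_{xy}|,\qquad Z(0)=S'-S .
\end{equation}
By \eqref{sde} and \eqref{dY}, $dZ_{xy}=\sum_zc_{xyz}\,d\beta_z$, where
\begin{align*}
c_{xyz}&=e^{-L_x-L_y}\Big[(X'_{xz}h_z-\bar\omega_x\delta_{xz})Y_{zy}+Y_{xz}(h_zX_{zy}-\bar\omega_y\delta_{zy})\Big]\\
&=e^{-L_x-L_y}\Big[\sqrt{h_z/h_x}\,M'_{xz}Y_{zy}+\sqrt{h_z/h_y}\,Y_{xz}M_{zy}\Big].
\end{align*}
Together with \eqref{h} and \eqref{Z}, this gives
\begin{equation}\label{c}
|c_{xyz}|\le|M'_{xz}|\,|Z_{zy}|+|Z_{xz}|\,|M_{zy}| .
\end{equation}
The matrices $X,X'$, whose norms can be as large as $\eta^{-1}$, have been replaced by contractions.

\subsection{Growth of the fourth moment}

We have $|Z_{xy}|\le2e^t/\eta$, so all stochastic integrals below have mean zero. It\^o's formula and \eqref{c} give
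\begin{align*}
\frac{d}{dt}\sum_{x,y}\E|Z_{xy}|^4&=4\sum_{x,y,z}\E\,|Z_{xy}|^2|c_{xyz}|^2\\
&\le8\sum_{x,y,z}\E\,|Z_{xy}|^2\Big(|M'_{xz}|^2|Z_{zy}|^2+|M_{zy}|^2|Z_{xz}|^2\Big).
\end{align*}
By Lemma~\ref{lem:mobius}, every row and every column of $M$ and $M'$ has Euclidean norm at most $1$. Using $2a^2a'^2\le a^4+a'^4$, we bound the right side by $16\sum_{x,y}\E|Z_{xy}|^4$. Gronwall's lemma yields
\begin{equation}\label{gron}
\frac1N\sum_{x,y}\E|Z_{xy}(t)|^4\le e^{16t}D^4 .
\end{equation}

\subsection{Return to the unit circle}

Keep only the diagonal terms in \eqref{gron}. By H\"older's inequality and \eqref{Z},
\[
\frac1N\sum_x\E\,h_x|Y_{xx}(t)|\le e^{3t}D .
\]
If $h_x\ge e^{-2t}$, then $|Y_{xx}|\le e^{2t}h_x|Y_{xx}|$. Otherwise we use $|Y_{xx}|\le2/\eta$ and \eqref{hmom}. Thus
\begin{equation}\label{Yt}
\frac1N\sum_x\E|Y_{xx}(t)|\le e^{5t}D+2\eta^{-1}e^{-t/4}.
\end{equation}
Next, $X(\infty)-X(t)=X(\infty)\big(\Omega(\infty)-\Omega(t)\big)X(t)$. The trace norm of this matrix is at most $\eta^{-2}\sum_z|\omega_z(\infty)-\omega_z(t)|$, and it dominates the sum of the moduli of the diagonal entries. By \eqref{tail},
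\[
\frac1N\sum_x\E|X_{xx}(\infty)-X_{xx}(t)|\le\eta^{-2}e^{-t/4},
\]
and the same holds for $X'$. Combined with \eqref{Yt}, this bounds the left side of \eqref{finite} by
\[
e^{5t}D+4\eta^{-2}e^{-t/4},\qquad t\ge0 .
\]
If $0<D\le1$, we choose $e^{21t/4}=1/D$ and obtain \eqref{finite}. The case $D=0$ is trivial, and the case $D>1$ follows from $|Y_{xx}|\le2/\eta$. This proves Proposition~\ref{prop:finite}.\qed

\subsection{Infinite volume}

\begin{proposition}\label{prop:infinite}
If $\|s\|_\infty,\|s'\|_\infty\le1-\eta$, then
\[
\E\big|X_{00}[s']-X_{00}[s]\big|\le5\eta^{-2}\,\|\hat s'-\hat s\|_{\ell^4}^{1/21}.
\]
\end{proposition}

\begin{proof}
Let $P$ be the projection onto a box $\Lambda\subset\Z^d$. Let $X^\Lambda$ be the matrix \eqref{X} built from $S_\Lambda=PSP$. The identity $X=S+S\Omega X$ gives
\[
PXP-X^\Lambda=(I-S_\Lambda\Omega)^{-1}PS(I-P)\Omega XP .
\]
The Hilbert--Schmidt norm of the right side is at most $\eta^{-2}\|PS(I-P)\|_{\rm HS}$. This is $o(|\Lambda|^{1/2})$ as $\Lambda$ grows, because $\hat s\in\ell^2$. Hence $|\Lambda|^{-1}\sum_{x\in\Lambda}|X_{xx}-X^\Lambda_{xx}|\to0$ uniformly in the phases, and likewise for $s'$. Apply Proposition~\ref{prop:finite} to $S_\Lambda$ and $S'_\Lambda$, for which $D\le\|\hat s'-\hat s\|_{\ell^4}$. The claim follows because $\E|X_{xx}[s']-X_{xx}[s]|$ does not depend on $x$.
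\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{A preliminary uniform bound}

The next bound does not depend on how close $\|s\|_\infty$ is to $1$.

\begin{proposition}\label{prop:uniform}
Let $\kappa,\gamma,p$ be as in Theorem~\ref{thm:crit}, and let $A\ge1$. Suppose that $s$ is continuous, that $\|s\|_\infty<1$, and that
\begin{equation}\label{hyp}
|\hat s(u)|\le A|u|^{-\kappa}\quad(u\ne0),\qquad \osc_Q(s)^2\ge A^{-1}r^\gamma
\end{equation}
for every cube $Q$ of side $r\le A^{-1}$. Then $\E|X_{00}[s]|^p\le C$, where $C$ depends only on $A,d,\kappa,\gamma,p$.
\end{proposition}

\begin{proof}
For $R\ge A$, let $\chi_R$ be the product of Poisson kernels with $\hat\chi_R(u)=e^{-|u|_1/R}$. It is a probability density on $\T^d$, and $\chi_R\ge cR^d$ on the cube of side $1/R$ centred at $0$. Put $s_R=\chi_R*s$.

We first show that smoothing creates absorption. Let $Q$ be the cube of side $1/R$ centred at $k$. Since $|s|\le1$,
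\[
1-|s_R(k)|^2\ge\int\chi_R(k-q)\,|s(q)-s_R(k)|^2\,dq\ge c\,\osc_Q(s)^2\ge cR^{-\gamma}.
\]
Therefore
\begin{equation}\label{absorb}
\|s_R\|_\infty\le1-cR^{-\gamma},\qquad |X_{00}[s_R]|\le CR^\gamma .
\end{equation}

Next we compare two consecutive scales. For $x\ge0$ we have $|e^{-x/2}-e^{-x}|\le\min(1,x)\le x^\kappa$. By \eqref{hyp}, the sequence $\hat s_{2R}-\hat s_R$ is bounded by $CR^{-\kappa}$. Its $\ell^2$ norm is at most $1$, so its $\ell^4$ norm is at most $CR^{-\kappa/2}$. Put $\Delta_R=X_{00}[s_{2R}]-X_{00}[s_R]$. Proposition~\ref{prop:infinite} and \eqref{absorb} give
\[
\E|\Delta_R|\le CR^{2\gamma-\kappa/42},\qquad|\Delta_R|\le CR^\gamma,
\]
and hence
\[
\E|\Delta_R|^p\le CR^{(p+1)\gamma-\kappa/42}.
\]
The exponent is negative by the choice of $p$.

Finally, $s_R\to s$ uniformly as $R\to\infty$, and $\|s\|_\infty<1$. Hence
\[
X_{00}[s]=X_{00}[s_A]+\sum_{j\ge0}\Delta_{2^jA}.
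\]
The $L^p$ norms of the terms are bounded by a convergent geometric series.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Fix $\lambda$ and $J$, and let $z=E+i\nu$ with $E\in J$ and $0<\nu\le1$. From \eqref{sz},
\[
s_z=1-2\lambda\int_0^\infty e^{i\xi z-\lambda\xi}\,e^{-i\xi\ep}\,d\xi .
\]
By (A), $|\hat s_z(u)|\le C|u|^{-\kappa}$ for $u\ne0$. Also
\[
|s_z(q)-s_z(q')|=\frac{2\lambda|\ep(q)-\ep(q')|}{|\ep(q)-z-i\lambda|\,|\ep(q')-z-i\lambda|}\ge c|\ep(q)-\ep(q')| .
\]
By (B) and \eqref{osc}, the symbol $s_z$ satisfies \eqref{hyp} with $A$ independent of $z$. Proposition~\ref{prop:uniform} and Lemma~\ref{lem:cayley} now give \eqref{moment}.

The passage from \eqref{moment} to the spectral type is standard; see \cite{Kle}. By Fatou's lemma, almost surely
\[
\liminf_{n\to\infty}\int_J|G_{00}(E+i/n)|^p\,dE<\infty .
\]
The measures $\pi^{-1}\im G_{00}(E+i/n)\,dE$ converge weakly to the spectral measure of $\delta_0$. This measure therefore has an $L^p$ density in the interior of $J$. Taking countably many intervals and all translates $\delta_x$, we find that the spectrum is almost surely purely absolutely continuous.

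To identify the spectrum, fix $e\in\sigma(T)$ and a rational $E$, and take a finitely supported approximate eigenvector of $T$ for $e$. Almost surely, $\lambda V$ is as close as we wish to $E-e$ on some translate of its support. Thus $E\in\sigma(H_\lambda)$, and $\sigma(H_\lambda)=\R$.\qed

\subsection{Proof of Theorem \ref{thm:signs}}

Write $a_v=|v|^{-\alpha}$ and $\gamma_0=2\alpha-d$. In this subsection, $v$ runs over one representative of each pair $\pm v\neq0$, and probabilities refer to the signs. Then
\[
\ep=\ep_0+2\sum_v\sigma_va_v\cos(v\cdot k).
\]
By the Salem--Zygmund bound \cite[Chapter 6]{Kah}, the block $2^j\le|v|<2^{j+1}$ almost surely has supremum norm $O(\sqrt j\,2^{-j\gamma_0/2})$. So $\ep$ is continuous.

For large $L$, split $\ep=\ep'+\ep''$, where $\ep''$ contains the terms with $|v|>L$. We always condition on $\ep'$. The inequalities of the appendix are applied to finite truncations of $\ep''$. Our bounds are uniform in the truncation and pass to the limit, since the series converges in $L^2(\T^d)$ uniformly in the signs.

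We verify (A) with $\kappa=3/10$ and (B) with $\gamma=\frac32\gamma_0$. This suffices, because $84\gamma<0.252$ and neither condition involves $\lambda$.

\medskip\noindent\emph{Condition (A).}
Fix $\xi$ and a large $u$. Put $L=|u|^{2/3}$ and $f=e^{i\xi\ep}$. Since $\alpha>1/2$, we have
\begin{equation}\label{a4}
L^{-\alpha}\le|u|^{-1/3},\qquad \sum_{|v|>L}a_v^4\le CL^{-2\alpha}.
\end{equation}
Flipping $\sigma_v$ multiplies $f$ by $e^{-4i\xi\sigma_va_v\cos(v\cdot k)}$. It therefore changes $\hat f(u)$ by at most
\[
2|\xi|a_v\big(|\hat f(u-v)|+|\hat f(u+v)|\big)+8\xi^2a_v^2 .
\]
By Parseval's identity and \eqref{a4}, the squares of these changes, summed over $|v|>L$, total at most $C(1+|\xi|)^4|u|^{-2/3}$. We apply \eqref{conc1} to the real and imaginary parts of $\hat f(u)$ and obtain
\begin{equation}\label{dev}
\PP\Big(\big|\hat f(u)-\E[\hat f(u)\,|\,\ep']\big|>(1+|\xi|)^2|u|^{-3/10}\Big)\le Ce^{-c|u|^{1/15}} .
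\end{equation}

The conditional mean of $f$ is $e^{i\xi\ep'}\Pi$, where $\Pi(k)=\prod_{|v|>L}\cos\big(2\xi a_v\cos(v\cdot k)\big)$. Put
\[
\Pi_1(k)=\exp\Big(-\xi^2\sum_{|v|>L}a_v^2\big(1+\cos(2v\cdot k)\big)\Big),\qquad
\Pi_0=\exp\Big(-\xi^2\sum_{|v|>L}a_v^2\Big).
\]
The bound $|\cos x-e^{-x^2/2}|\le Cx^4$ gives $|\Pi-\Pi_1|\le C\xi^4L^{-2\alpha}$. Both exponents above are nonpositive, so
\[
\|\Pi_1-\Pi_0\|_2\le\xi^2\Big\|\sum_{|v|>L}a_v^2\cos(2v\cdot k)\Big\|_2\le C\xi^2L^{-\alpha}.
\]
The factor $\Pi_0\le1$ is constant in $k$, and
\[
\big|\widehat{e^{i\xi\ep'}}(u)\big|\le|\xi|\,\|\nabla\ep'\|_2/|u|\le C|\xi|L/|u| .
\]
Altogether,
\begin{equation}\label{mean}
\big|\E[\hat f(u)\,|\,\ep']\big|\le C(1+|\xi|)^4|u|^{-1/3}.
\end{equation}

Use \eqref{dev} and \eqref{mean} at the $O(|u|^2)$ points $\xi\in|u|^{-1}\Z$ with $|\xi|\le|u|$. By the Borel--Cantelli lemma, almost surely $|\hat f(u)|\le C(1+|\xi|)^4|u|^{-3/10}$ at all these points, for all but finitely many $u$. Since $|\partial_\xi\hat f(u)|\le\|\ep\|_2$, the bound extends to all $|\xi|\le|u|$. For $|\xi|>|u|$, and for the exceptional $u$, it follows from $|\hat f(u)|\le1$ after enlarging $C$. This proves (A).

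\medskip\noindent\emph{Condition (B).}
Let $R$ be a large power of $2$, and put $L=R^{3/2}$. Partition $\T^d$ into $R^d$ cubes of side $2\pi/R$, and let $Q$ be one of them. For $|v|>L$, the means of $\cos(v\cdot k)$ and $\cos(2v\cdot k)$ over $Q$ are $O(R/L)$. Hence $\osc_Q(\cos(v\cdot k))^2\ge1/4$. The quantity $F=\osc_Q(\ep)$ thus satisfies
\[
\E[F^2\,|\,\ep']\ge\sum_{|v|>L}a_v^2\ge cL^{-\gamma_0}.
\]
It is a convex function of $(\sigma_v)_{|v|>L}$. Since $\osc_Q(g)^2\le R^d\|g\|_2^2$, its Lipschitz constant $\ell$ obeys
\[
\ell^2\le2R^dL^{-2\alpha}=2R^{-d/2}L^{-\gamma_0}.
\]
By \eqref{conc2}, for a suitable $c'>0$,
\[
\PP\big(F^2<c'R^{-\gamma}\big)\le Ce^{-cR^{d/2}}.
\]
These probabilities are summable over all $R$ and $Q$. So, almost surely, (B) holds for all sufficiently small cubes of these partitions. Any small cube contains one of them of comparable size, and (B) follows from the first formula in \eqref{osc}.\qed

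\subsection{Proof of Corollary \ref{cor:explicit}}

Write $\ep=w\circ\phi$, where $\phi(k)=\sum_j\cos k_j$ and $w(\theta)=\sum_{j\ge0}2^{-bj}\cos(2^j\theta)$. Let $w_n$ be the sum of the terms of $w$ with $j<n$. Then $|w_n'|\le C2^{(1-b)n}$. We verify (A) with $\kappa=1/3$ and (B) with $\gamma=4b$. The assumption on $b$ is exactly $84\gamma<\kappa$.

\medskip\noindent\emph{Condition (A).}
Let $\|\cdot\|_{\mathbb A}$ be the sum of the moduli of the Fourier coefficients of a function on $\T$. This norm is submultiplicative, and $\|g\|_{\mathbb A}\le\|g\|_\infty+2\|g'\|_\infty$. Take the least $n\ge0$ with $2^{bn}\ge1+|\xi|$. Then
\[
\|e^{i\xi w}\|_{\mathbb A}\le e^{|\xi|\,\|w-w_n\|_{\mathbb A}}\,\|e^{i\xi w_n}\|_{\mathbb A}\le C(1+|\xi|)^{1+1/b}.
\]
For every integer $N$, the Fourier coefficients of $e^{iN\phi}$ are products of Bessel functions:
\[
\big|\widehat{e^{iN\phi}}(u)\big|=\prod_j|J_{u_j}(N)| .
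\]
Each factor is at most $1$. By Landau's inequality \cite{Lan}, $|J_l(x)|\le|l|^{-1/3}$ for all integers $l\ne0$ and all real $x$. So the product is at most $C|u|^{-1/3}$, uniformly in $N$. Expanding $e^{i\xi w}$ in its Fourier series gives (A).

\medskip\noindent\emph{Condition (B).}
Let $J$ be an interval of length $2\pi2^{-n}$, and let $j=n+l$ with $l\ge0$. On $J$, the functions $\cos(2^{j'}\theta)$ with $j'\ge n$ are orthogonal to each other and to the constants. Splitting $J$ into periods of $\cos(2^j\theta)$ gives
\[
\big|\avg_J w_n(\theta)\cos(2^j\theta)\big|\le C2^{(1-b)n-j}.
\]
Consequently
\[
\osc_J(w)\ge\big|\avg_Jw(\theta)\cos(2^j\theta)\big|\ge2^{-bn}\big(\tfrac122^{-bl}-C2^{-l}\big).
\]
Fixing a large $l$, we obtain $\osc_J(w)\ge c|J|^b$. By passing to a subinterval, the same holds for every interval of length at most $2\pi$.

Now let $Q$ have side $r\le1$. Its first edge contains an interval $J_1$ of length $r/4$ at distance at least $r/4$ from $\pi\Z$. On $J_1$, the function $|\sin k_1|$ is at least $cr$ and varies by a bounded factor. For fixed $k_2,\dots,k_d$, the function $\phi$ thus maps $J_1$ with bounded distortion onto an interval of length at least $cr^2$. Hence $\avg_{J_1}|\ep-a|^2\ge cr^{4b}$ for every constant $a$. Averaging over $k_2,\dots,k_d$ proves (B).\qed

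\appendix
\section{Two concentration inequalities}

Let $\sigma$ be uniform on $\{-1,1\}^n$, and let $\sigma^{(j)}$ be obtained by flipping its $j$-th coordinate. The constants below are absolute.

If $F$ is real and $\sum_j(F(\sigma)-F(\sigma^{(j)}))^2\le\ell^2$ for every $\sigma$, then \cite[Chapter 5]{BLM}
\begin{equation}\label{conc1}
\PP\big(|F-\E F|>x\big)\le2e^{-cx^2/\ell^2},\qquad x>0 .
\end{equation}

If $F\ge0$ is convex and $\ell$-Lipschitz on $\R^n$ for the Euclidean norm, then
\begin{equation}\label{conc2}
\PP\big(|F-(\E F^2)^{1/2}|>x\big)\le Ce^{-cx^2/\ell^2},\qquad x>0 .
\end{equation}
This is Talagrand's inequality \cite{Tal}. It is usually stated with the median, which by the same inequality differs from $(\E F^2)^{1/2}$ by at most $C\ell$.

\end{document}
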